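\documentclass[11pt]{article}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Busemann--Petty problem for the Euclidean ball:\\
the answer is negative in dimensions five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq5$, we construct an origin-symmetric convex body whose
central hyperplane sections are all smaller than those of the Euclidean
ball, but whose volume is larger. Such bodies were known for $n\geq7$
from the work of Giannopoulos and Bourgain, and they do not exist for
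$n\leq4$. Our examples have smaller sections in all dimensions
$4,\ldots,n-1$ at once. We also solve the local problem: for
$4\leq k\leq n-1$, smaller $k$-dimensional sections force smaller volume
in a $C^s$-neighborhood of the ball if and only if $s\geq k-1$. Finally,
the ball can be replaced in the counterexample by any symmetric body with
$C^2$ boundary of positive curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{central section} of a convex body $K\subset\R^n$ is its
intersection with a linear subspace. All bodies in this paper are
origin-symmetric. Busemann and Petty \cite{BP} asked whether the
inequalities
\begin{equation}\label{eq:BP}
 \vol_{n-1}(K\cap\xi^\perp)\leq\vol_{n-1}(L\cap\xi^\perp),
 \qquad \xi\in\Sph^{n-1},
\end{equation}
imply $\vol_n(K)\leq\vol_n(L)$. We study this question when $L$ is
prescribed, and above all when $L$ is the Euclidean unit ball $B_2^n$.

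This case is an extremal problem. Put
\begin{equation}\label{eq:slicing}
 S(K):=\frac{\vol_n(K)^{(n-1)/n}}
 {\max_{\xi}\vol_{n-1}(K\cap\xi^\perp)}.
\end{equation}
By scaling, the answer for $L=B_2^n$ is affirmative exactly when the ball
maximizes $S$, that is, when the ball gives the best constant in the
slicing inequality for symmetric bodies in $\R^n$.

The first counterexamples to the Busemann--Petty problem all had a ball
in the role of $L$. Larman and Rogers \cite{LR} found one for $n\geq12$,
Ball \cite{Ball} used a cube for $n\geq10$, and Giannopoulos \cite{Gia}
used a cylinder for $n\geq7$. Bourgain \cite{Bou} considered the local
problem. He showed that for $n\geq7$ the body $K$ can be a small
perturbation of the ball, and that this is impossible for $n=3$.

The remaining dimensions of the general problem were treated through
Lutwak's intersection bodies \cite{Lut}. The answer is negative for
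$n\geq5$ \cite{Pap,Gar1,Zh1} and affirmative for $n\leq4$
\cite{Gar2,Zh2}; a unified solution is given in \cite{GKS}. This method
produces a counterexample by starting from a body $L$ that is \emph{not}
an intersection body, and so it does not apply to the ball. To the best
of our knowledge, the case $L=B_2^n$ has remained open for $n=5$ and
$n=6$, in both its global and its local form.

The same question can be asked for sections of dimension $k<n-1$. With
$L$ unrestricted, the answer is negative for $k\geq4$ by the work of
Bourgain and Zhang \cite{BZ}; see also \cite{Kol,RZ}. Lin, Liu and Xiong
\cite{LLX} recently obtained an affirmative answer for $k=2,3$.

We settle the problem for the ball in the two missing dimensions, and for
all $k\geq4$. Write $\kappa_k=\vol_k(B_2^k)$, let $G(n,k)$ be the set of
$k$-dimensional subspaces of $\R^n$, and let $\rho_K$ be the radial
function of $K$. The examples come from a single rational profile,
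\[
 \varphi_4(t)=\frac{1-6t^2+t^4}{(1+t^2)^4},
\]
which does not depend on the dimension.

\begin{theorem}\label{thm:main}
For every $n\geq5$ there are $a,\lambda>0$ such that
\begin{equation}\label{eq:example}
 \rho_K(u)=\bigl(1-a\varphi_4(\lambda u_n)\bigr)^{1/(n-1)},
 \qquad u\in\Sph^{n-1},
\end{equation}
defines a convex body of revolution with $\vol_n(K)>\kappa_n$ and
\[
 \vol_k(K\cap E)<\kappa_k
 \qquad\text{for all }4\leq k\leq n-1\text{ and all }E\in G(n,k).
\]
For $n=5$ and $n=6$ one may take $a=10^{-9}$ and $\lambda=10^4$.
\end{theorem}

Thus the ball maximizes \eqref{eq:slicing} if and only if $n\leq4$.

The local problem depends on the topology, and we determine this
dependence exactly. Call a convex body $K$ \emph{$k$-admissible} if
$\vol_k(K\cap E)\leq\kappa_k$ for every $E\in G(n,k)$.

\begin{theorem}\label{thm:threshold}
Let $4\leq k\leq n-1$, and let $s\geq0$ be real. The following are
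equivalent.
\begin{enumerate}
\item[(i)] There is $\delta>0$ such that every $k$-admissible body $K$
with $\|\rho_K-1\|_{C^s}<\delta$ satisfies $\vol_n(K)\leq\kappa_n$.
\item[(ii)] $s\geq k-1$.
\end{enumerate}
\end{theorem}

In $\R^5$, for instance, there are counterexamples arbitrarily close to
the ball in $C^{2,\alpha}$ for every $\alpha<1$, and there are none in a
$C^3$-neighborhood of it. In Theorem~\ref{thm:excess} we show that the
largest excess of volume at distance $\varepsilon$ from the ball is of
order $\varepsilon^2$, up to a logarithmic factor.

The construction does not depend on the symmetries of the ball.

\begin{theorem}\label{thm:general}
Let $4\leq k\leq n-1$, and let $L\subset\R^n$ be a convex body with $C^2$
boundary of positive curvature. For every $\delta>0$ there is a convex
body $K$ with $\|\rho_K-\rho_L\|_{C^2}<\delta$ such that
\[
 \vol_k(K\cap E)<\vol_k(L\cap E)\quad\text{for all }E\in G(n,k),
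 \qquad \vol_n(K)>\vol_n(L).
\]
\end{theorem}

The two bodies in \eqref{eq:BP} therefore play very different roles. By
Lutwak's theorem, an intersection body can never be the body $K$ of a
counterexample. For $n\geq5$, every smooth positively curved body is the
body $L$ of one.

Section~\ref{sec:prelim} collects the facts that we use.
Section~\ref{sec:bodies} constructs the examples and proves
Theorem~\ref{thm:main}. Section~\ref{sec:threshold} establishes an
interpolation inequality and derives Theorem~\ref{thm:threshold} from it.
Section~\ref{sec:excess} estimates the excess of volume, and
Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Two remarks,
on the critical dimension and on extremal bodies, are in
Section~\ref{sec:remarks}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to
line. They may depend on $n$, $k$ and $s$, and in
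Section~\ref{sec:general} on $L$. They never depend on $\lambda$.

\subsection{Radial functions, sections, and convexity}

We write $\sigma$ for the uniform probability measure on a sphere. For a
continuous function $f$ on $\Sph^{n-1}$ and $E\in G(n,k)$, let
\[
 R_kf(E):=\int_{\Sph^{n-1}\cap E}f\dd\sigma.
\]
Integration in polar coordinates gives
\begin{equation}\label{eq:polar}
 \vol_k(K\cap E)=\kappa_kR_k(\rho_K^k)(E),
 \qquad
 \vol_n(K)=\kappa_n\int\rho_K^n\dd\sigma.
\end{equation}
If $k\leq j\leq n$ and $F\in G(n,j)$, uniqueness of the invariant measure
on the sphere of $F$ shows that
\begin{equation}\label{eq:average}
 R_jf(F)=\int_{\{E\in G(n,k):\,E\subset F\}}R_kf(E)\dd E,
\end{equation}
where $\mathrm dE$ is the invariant probability measure. In particular,
$R_kf>0$ implies $R_jf>0$.

By $\|f\|_{C^s}$ we mean the $C^s$ norm, on $\{1/2\leq|x|\leq2\}$, of the
extension of $f$ that is homogeneous of degree zero. Derivatives are
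measured in the operator norm, and for noninteger $s$ we use the H\"older
norm. Restriction to a great subsphere does not increase this norm.

A positive even function $\rho\in C^2(\Sph^{n-1})$ is the radial function
of a convex body of positive curvature if and only if
\begin{equation}\label{eq:curvature}
 (1/\rho)''+1/\rho>0
\end{equation}
along every great circle parametrized by arc length. Indeed,
\eqref{eq:curvature} says that the Hessian of the Minkowski functional at
each $u\in\Sph^{n-1}$ is positive definite on $u^\perp$. By compactness,
this condition is open in $C^2$.

\begin{lemma}\label{lem:convex}
Let $p>0$, and let $y\in C^2(\Sph^{n-1})$ be even. If $p|y''|<1-y$ along
every great circle, then $(1-y)^p$ is the radial function of a convex
body.
\end{lemma}

\begin{proof}
For $h=(1-y)^{-p}$ we have
\[
 h''+h=p(p+1)(1-y)^{-p-2}(y')^2+(1-y)^{-p-1}(1-y+py'')>0.\qedhere
\]
\end{proof}

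Volumes will be estimated by Taylor's formula. For each $q>1$,
\begin{equation}\label{eq:Taylor}
 1-qy+c_qy^2\leq(1-y)^q\leq1-qy+C_qy^2,\qquad |y|\leq\tfrac12,
\end{equation}
with $c_q,C_q>0$.

\subsection{Spherical harmonics and the Poisson semigroup}

The material of this subsection is needed only in
Section~\ref{sec:threshold}. We work on $\Sph^k\subset\R^{k+1}$, where
$k\geq2$. Let $\Pi_\ell$ be the orthogonal projection onto the spherical
harmonics of degree $\ell$, and let $Z_\ell(\ip uv)$ be its kernel with
respect to $\sigma$. We use three classical results.

\begin{enumerate}
\item[(a)] The spherical Radon transform $Rf(\xi):=R_kf(\xi^\perp)$
multiplies harmonics of even degree $\ell$ by
\[
 (-1)^{\ell/2}\,
 \frac{\Gamma(k/2)\,\Gamma((\ell+1)/2)}{\sqrt\pi\,\Gamma((\ell+k)/2)};
\]
see \cite[Section~3.4]{Gro}.

\item[(b)] If $s\geq1$ and $N\geq0$ are integers and $f\in C^s(\Sph^k)$,
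there is a polynomial $p$ of degree at most $N$ with
$\|f-p\|_\infty\leq C(N+1)^{-s}\|f\|_{C^s}$. This is Jackson's theorem on
the sphere \cite{Rag}.

\item[(c)] There are $J$ and $C$, depending only on $k$, such that for
every $b\in C^\infty(\R)$ supported in $[1/2,2]$ and every $N\geq1$,
\[
 \Bigl|\sum_\ell b(\ell/N)Z_\ell(\cos\theta)\Bigr|
 \leq C\|b\|_{C^J}\frac{N^k}{(1+N\theta)^{k+1}},
 \qquad 0\leq\theta\leq\pi;
\]
see \cite{NPW} and \cite[Section~2.6]{DX}.
\end{enumerate}

The Poisson semigroup $P_t=\sum_\ell e^{-t\ell}\Pi_\ell$ has the positive
symmetric kernel
\[
 \frac{1-r^2}{(1-2r\cos\theta+r^2)^{(k+1)/2}},\qquad r=e^{-t},
\]
whose integral is $1$. If $t=1/N\leq1$, then $1-r^2\geq c/N$ and
$1-2r\cos\theta+r^2\leq N^{-2}+\theta^2$. The kernel is then at least
$cN^k(1+N\theta)^{-k-1}$. Hence (c) gives, for continuous $f$, the
pointwise estimate
\begin{equation}\label{eq:domination}
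 \Bigl|\sum_\ell b(\ell/N)\Pi_\ell f\Bigr|
 \leq C\|b\|_{C^J}\,P_{1/N}|f|.
\end{equation}

\section{The bodies of revolution and their sections}\label{sec:bodies}

If $\rho_K^{n-1}=1-y$, the hyperplane sections of $K$ depend linearly on
$y$, while the volume is a strictly convex function of $y$. Gaining volume
from this convexity is the principle behind the perturbative examples in
\cite{LR,Bou}. To use it, we need a function whose Radon transform is
positive and whose mean is extremely small compared with the mean of its
square. We obtain one from the plane-wave decomposition of the Poisson
kernel of a half-space.

\subsection{The profile and its Radon transform}

Fix $4\leq k\leq n-1$, and define
\[
 \varphi_k(t):=\operatorname{Re}\frac1{(1+it)^k},\qquad t\in\R.
\]
For $k=4$ this is the function of the Introduction. It is even,
$\varphi_k(0)=1$, and
\begin{equation}\label{eq:derivatives}
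 |\varphi_k^{(j)}(t)|\leq
 \frac{k(k+1)\cdots(k+j-1)}{(1+t^2)^{(k+j)/2}},\qquad j=0,1,2,\ldots
\end{equation}
For $\lambda\geq1$ and $e\in\Sph^{n-1}$, put
\[
 f_{\lambda,e}(u):=\varphi_k(\lambda\ip ue),
 \qquad f_\lambda:=f_{\lambda,e_n}.
\]
Let $e|E$ denote the orthogonal projection of $e$ onto $E$.

\begin{lemma}\label{lem:Radon}
For every $E\in G(n,k)$,
\begin{equation}\label{eq:Radon}
 R_kf_{\lambda,e}(E)
 =\Bigl(1+\lambda^2\,\bigl|e|E\bigr|^2\Bigr)^{-(k+1)/2}>0.
\end{equation}
\end{lemma}

\begin{proof}
Writing $e^{-|x|}$ as a mixture of Gaussians gives the classical formula
\[
 \int_{\R^k}e^{-|x|}e^{-i\ip xz}\dd x=c_k(1+|z|^2)^{-(k+1)/2},
 \qquad z\in\R^k;
\]
see \cite[Chapter~I, Theorem~1.14]{SW}. Pass to polar coordinates and use
$\int_0^\infty r^{k-1}e^{-r\zeta}\dd r=(k-1)!\,\zeta^{-k}$, valid for
$\operatorname{Re}\zeta>0$. After normalizing at $z=0$, we obtain
\[
 \int_{\Sph^{k-1}}\frac{\dd\sigma(u)}{(1+i\ip uz)^k}
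 =(1+|z|^2)^{-(k+1)/2}.
\]
Apply this in $E$ with $z=\lambda\,e|E$, and take real parts.
\end{proof}

\begin{lemma}\label{lem:estimates}
For $\lambda\geq1$ and $s\geq0$,
\[
 0<\int f_\lambda\dd\sigma\leq\frac C{\lambda^k},\qquad
 \int f_\lambda^2\dd\sigma\geq\frac c\lambda,\qquad
 \|f_\lambda\|_{C^s}\leq C\lambda^s.
\]
\end{lemma}

\begin{proof}
Let $E$ be uniformly distributed in $G(n,k)$, and let
$r=\bigl|e_n|E\bigr|$. By \eqref{eq:average} and \eqref{eq:Radon},
\begin{equation}\label{eq:mean}
 \int f_\lambda\dd\sigma=\E\,(1+\lambda^2r^2)^{-(k+1)/2}.
\end{equation}
The variable $r$ has the law of $|(u_1,\ldots,u_k)|$ for $u$ uniform on
$\Sph^{n-1}$, so $\mathbb P(r\leq t)\leq Ct^k$ for all $t>0$. Splitting
the range of $\lambda r$ dyadically bounds \eqref{eq:mean} by
\[
 C\lambda^{-k}\Bigl(1+\sum_{j\geq0}2^{(j+1)k}\,2^{-j(k+1)}\Bigr)
 \leq C\lambda^{-k}.
\]
Next, $\varphi_k\geq1/2$ on an interval $[-t_0,t_0]$, and the band
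$\{|u_n|\leq t_0/\lambda\}$ has measure at least $c/\lambda$. This gives
the second estimate. For integer $s$, the third follows from
\eqref{eq:derivatives} and the chain rule. For other $s$ it follows by
interpolation between the neighboring integers.
\end{proof}

\subsection{Comparison with the ball}

\begin{theorem}\label{thm:family}
Let $4\leq k\leq n-1$. There is $M>0$ such that, for all sufficiently
large $\lambda$,
\[
 \rho_{K_\lambda}:=\bigl(1-M\lambda^{1-k}f_\lambda\bigr)^{1/(n-1)}
\]
defines a convex body with $\vol_n(K_\lambda)>\kappa_n$ and
\[
 \vol_j(K_\lambda\cap F)<\kappa_j
 \qquad\text{for all }k\leq j\leq n-1\text{ and all }F\in G(n,j).
\]
Moreover, $\rho_{K_\lambda}\to1$ in $C^s$ for every $s<k-1$.
\end{theorem}

\begin{proof}
Put $a=M\lambda^{1-k}$. For each fixed $M$ and each $s<k-1$,
Lemma~\ref{lem:estimates} gives
\[
 \|af_\lambda\|_{C^s}\leq CM\lambda^{s-(k-1)}\longrightarrow0.
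\]
This proves the last assertion. Since $k\geq4$, we may take $s=2$, and
Lemma~\ref{lem:convex} shows that $K_\lambda$ is convex for large
$\lambda$.

Let $k\leq j\leq n-1$. Concavity of $t\mapsto t^{j/(n-1)}$ gives
\[
 \rho_{K_\lambda}^{\,j}\leq1-\frac j{n-1}\,af_\lambda.
\]
By \eqref{eq:Radon} and \eqref{eq:average}, $R_jf_\lambda>0$. The
inequalities for the sections now follow from \eqref{eq:polar}.

Finally, \eqref{eq:Taylor} with $q=n/(n-1)$ and
Lemma~\ref{lem:estimates} yield
\[
 \frac{\vol_n(K_\lambda)}{\kappa_n}-1
 \geq-qa\int f_\lambda\dd\sigma+c_qa^2\int f_\lambda^2\dd\sigma
 \geq a\lambda^{-k}(cM-C),
\]
where $c$ and $C$ do not depend on $M$. It remains to choose $M>C/c$.
\end{proof}

The case $k=4$ proves the first assertion of Theorem~\ref{thm:main}.

\subsection{Explicit examples in dimensions five and six}

Let $n\in\{5,6\}$, $k=4$, $a=10^{-9}$, $\lambda=10^4$, and
$y=af_\lambda$. We check that the body \eqref{eq:example} has the required
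properties. The argument for the sections in the preceding proof used only
$0<a<1$, so we must verify convexity and the inequality for the volume.

By \eqref{eq:derivatives}, along every great circle,
\[
 |y|\leq a,\qquad |y''|\leq a(20\lambda^2+4\lambda)<2.001.
\]
Since $1/(n-1)\leq1/4$, Lemma~\ref{lem:convex} applies.

In \eqref{eq:mean}, $r^2$ has the law of
$(\gamma_1^2+\cdots+\gamma_4^2)/(\gamma_1^2+\cdots+\gamma_n^2)$, where the
$\gamma_i$ are independent standard Gaussian variables. The expectation in
\eqref{eq:mean} is therefore larger for $n=6$ than for $n=5$. For $n=6$,
the density of $r^2$ is $2x$ on $[0,1]$. In both dimensions, then,
\[
 \int f_\lambda\dd\sigma
 \leq\int_0^\infty\frac{2x\dd x}{(1+\lambda^2x)^{5/2}}
 =\frac8{3\lambda^4}.
\]
Since $|\varphi_4''|\leq20$, we have $\varphi_4(t)\geq1-10t^2\geq3/5$ for
$|t|\leq1/5$. The density of $u_n$ is $\frac34(1-t^2)$ for $n=5$ and
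$\frac8{3\pi}(1-t^2)^{3/2}$ for $n=6$. Both exceed $7/10$ when
$|t|\leq1/(5\lambda)$. Hence
\[
 \int f_\lambda^2\dd\sigma
 \geq\frac9{25}\cdot\frac7{10}\cdot\frac2{5\lambda}>\frac1{10\lambda}.
\]
For $q=n/(n-1)\in\{5/4,6/5\}$ and $|y|\leq a$, Taylor's formula gives
\[
 (1-y)^q\geq1-qy+\frac{q(q-1)}{2(1+a)}y^2\geq1-qy+\frac q{11}y^2.
\]
Consequently,
\[
 \frac{\vol_n(K)}{\kappa_n}-1
 \geq\frac{qa}{\lambda^4}\Bigl(\frac{a\lambda^3}{110}-\frac83\Bigr)
 =\frac{qa}{\lambda^4}\Bigl(\frac{100}{11}-\frac83\Bigr)>0.
\]
This completes the proof of Theorem~\ref{thm:main}.

\section{The exact smoothness threshold}\label{sec:threshold}

We now show that the functions $f_\lambda$ are extremal, up to a constant,
among all functions with nonnegative Radon transform.

\subsection{An interpolation inequality}

\begin{theorem}\label{thm:interpolation}
Let $2\leq k\leq n-1$. If $\psi\in C^{k-1}(\Sph^{n-1})$ is even and
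$R_k\psi\geq0$, then
\begin{equation}\label{eq:interpolation}
 \int\psi^2\dd\sigma\leq C_k\,\|\psi\|_{C^{k-1}}\int\psi\dd\sigma,
\end{equation}
where $C_k$ depends only on $k$.
\end{theorem}

We bound each Littlewood--Paley block of $\psi$ in two ways and take the
smaller bound, in the spirit of Hedberg's pointwise method \cite{Hed}. That
method usually ends with a maximal inequality, which is not available in
$L_1$. The following lemma replaces it.

\begin{lemma}\label{lem:telescoping}
Let $g\geq0$ be continuous on $\Sph^k$ and not identically zero. Let $A>0$
and $Q\geq4$. Put $v_j=P_{2^{-j}}g$ and $x_j=Q^jv_j/A$. Then
\[
 \sum_{j\geq0}\int v_j\min\{x_j,x_j^{-1}\}\dd\sigma
 \leq\frac{16}3\int g\dd\sigma.
\]
\end{lemma}

\begin{proof}
For $j\geq-1$, set
\[
 I_j:=\int\frac{v_j}{1+x_j}\dd\sigma,
 \qquad\text{so that}\qquad 0\leq I_j\leq\int g\dd\sigma.
\]
Let $j\geq0$. The function $H(z)=z/(1+Q^{j-1}z/A)$ is concave on
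$[0,\infty)$, and $v_{j-1}=P_{2^{-j}}v_j$. Jensen's inequality gives
\[
 I_{j-1}=\int H(P_{2^{-j}}v_j)\dd\sigma
 \geq\int H(v_j)\dd\sigma=\int\frac{v_j}{1+x_j/Q}\dd\sigma.
\]
For $x>0$,
\[
 \frac1{1+x/Q}-\frac1{1+x}=\frac{(Q-1)x}{(Q+x)(1+x)}
 \geq\frac34\,\frac x{(1+x)^2}\geq\frac3{16}\min\{x,x^{-1}\}.
\]
Therefore
\[
 I_{j-1}-I_j\geq\frac3{16}\int v_j\min\{x_j,x_j^{-1}\}\dd\sigma,
\]
and summation over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
It suffices to treat $n=k+1$. Indeed, we can then apply
\eqref{eq:interpolation} on the sphere of every $F\in G(n,k+1)$ and average
over $F$.

We may assume that $\psi\neq0$. Put
\[
 s=k-1,\qquad A=\|\psi\|_{C^s},\qquad m=\int\psi\dd\sigma,
 \qquad g=R(R\psi).
\]
Then $g\geq0$ and $\int g\dd\sigma=m$. By (a),
\begin{equation}\label{eq:inversion}
 \Pi_\ell\psi=\beta(\ell)\Pi_\ell g,\qquad
 \beta(z):=\frac{\pi\,\Gamma((z+k)/2)^2}
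 {\Gamma(k/2)^2\,\Gamma((z+1)/2)^2};
\end{equation}
for odd $\ell$ both sides vanish. In particular, $g\neq0$. Define $v_j$ and
$x_j$ as in Lemma~\ref{lem:telescoping}, with $Q=4^s$.

Choose a real $\chi\in C^\infty(\R)$, supported in $[1/2,2]$, such that
$\sum_{j\geq0}\chi(2^{-j}x)^2=1$ for $x\geq1$. Let
$D_j=\sum_\ell\chi(2^{-j}\ell)\Pi_\ell$. Parseval's identity reads
\begin{equation}\label{eq:Parseval}
 \int\psi^2\dd\sigma=m^2+\sum_{j\geq0}\int(D_j\psi)^2\dd\sigma.
\end{equation}

The first bound for $D_j\psi$ uses smoothness. By \eqref{eq:domination},
the operators $D_j$ are uniformly bounded in the supremum norm. Also,
$D_j$ annihilates polynomials of degree at most $2^{j-1}$. Thus (b) gives
\begin{equation}\label{eq:first}
 |D_j\psi|\leq CA\,2^{-js}.
\end{equation}

The second bound uses positivity. By \eqref{eq:inversion},
\[
 D_j\psi=2^{js}\sum_\ell b_j(2^{-j}\ell)\Pi_\ell g,
 \qquad b_j(x):=\chi(x)\,2^{-js}\beta(2^jx).
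\]
The function $\beta$ is holomorphic for $\operatorname{Re}z>0$, and
Stirling's formula gives $|\beta(z)|\leq C|z|^{k-1}$ for
$\operatorname{Re}z\geq1/4$. The functions $2^{-js}\beta(2^jz)$ are
therefore uniformly bounded on the complex $1/4$-neighborhood of
$[1/2,2]$. By Cauchy's estimates, $\sup_j\|b_j\|_{C^J}<\infty$. Since
$g\geq0$, \eqref{eq:domination} gives
\begin{equation}\label{eq:second}
 |D_j\psi|\leq C\,2^{js}v_j.
\end{equation}

Combining \eqref{eq:first} and \eqref{eq:second}, we obtain
\[
 (D_j\psi)^2\leq C\min\{Q^jv_j^2,\,A^2Q^{-j}\}
 =CA\,v_j\min\{x_j,x_j^{-1}\}.
\]
By Lemma~\ref{lem:telescoping}, the sum in \eqref{eq:Parseval} is at most
$CAm$. Since $0\leq m\leq A$, we also have $m^2\leq Am$, and
\eqref{eq:interpolation} follows.
\end{proof}

\subsection{The local problem}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
If $s<k-1$, the bodies of Theorem~\ref{thm:family} show that (i) fails.

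Suppose that $s\geq k-1$. Let $K$ be $k$-admissible, with
$\|\rho_K-1\|_{C^s}<\delta\leq1$, and put $\psi=1-\rho_K^k$. Then
$\|\psi\|_{C^{k-1}}\leq C\delta$. By \eqref{eq:polar}, $R_k\psi\geq0$, and
hence $\int\psi\dd\sigma\geq0$. For small $\delta$, \eqref{eq:Taylor} and
Theorem~\ref{thm:interpolation} give
\[
 \frac{\vol_n(K)}{\kappa_n}
 =\int(1-\psi)^{n/k}\dd\sigma
 \leq1-\Bigl(\frac nk-C\delta\Bigr)\int\psi\dd\sigma\leq1.\qedhere
\]
\end{proof}

\section{The size of the excess volume}\label{sec:excess}

For $\varepsilon>0$, put
\[
 \Delta_{n,k}(\varepsilon):=\sup\Bigl\{\frac{\vol_n(K)}{\kappa_n}-1:\
 K\text{ is $k$-admissible},\ \|\rho_K-1\|_\infty\leq\varepsilon\Bigr\}.
\]
A single function $f_\lambda$ gains volume only in a thin band. To gain
volume on the whole sphere, we superpose many bands.

\begin{theorem}\label{thm:excess}
Let $4\leq k\leq n-1$. For all sufficiently small $\varepsilon>0$,
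\[
 \frac{c\,\varepsilon^2}{\log(1/\varepsilon)}
 \leq\Delta_{n,k}(\varepsilon)\leq C\varepsilon^2.
\]
\end{theorem}

\begin{proof}
For a body in the supremum, $\psi=1-\rho_K^k$ satisfies
$\int\psi\dd\sigma\geq0$ and $|\psi|\leq C\varepsilon$. The upper bound
follows from \eqref{eq:Taylor}.

For the lower bound, let $\lambda=\varepsilon^{-1/2}$ and
$N=\lceil\lambda\log\lambda\rceil$. Choose $\xi_1,\ldots,\xi_N$
independently and uniformly on $\Sph^{n-1}$. With $w(t)=(1+t^2)^{-1}$, set
\[
 F(u)=\sum_{i=1}^Nf_{\lambda,\xi_i}(u),\qquad
 W(u)=\sum_{i=1}^Nw(\lambda\ip u{\xi_i}).
\]
By \eqref{eq:derivatives}, $|F|\leq W$ and $|F''|\leq C\lambda^2W$ along
every great circle.

We first bound $W$. For fixed $u$, the variable $\ip u{\xi_i}$ has a
bounded density, so $\E\,w(\lambda\ip u{\xi_i})\leq C/\lambda$. Since
$e^x\leq1+2x$ on $[0,1]$, independence gives
\[
 \E\,e^{W(u)}\leq(1+2C/\lambda)^N\leq\lambda^{C_1}.
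\]
The sphere has a $1/\lambda$-net with at most $(3\lambda)^n$ points, and
$w(t+h)\leq3w(t)$ for $|h|\leq1$. By Markov's inequality and a union bound,
there is $C_2$ such that the event
\[
 \Omega=\Bigl\{\max_uW(u)\leq C_2\log\lambda\Bigr\}
\]
has probability at least $1-\lambda^{-4}$.

Next, let $X=\int F^2\dd\sigma$. By independence and
Lemma~\ref{lem:estimates},
\[
 \E X=N\int f_\lambda^2\dd\sigma
 +N(N-1)\Bigl(\int f_\lambda\dd\sigma\Bigr)^2\geq c\log\lambda.
\]
For large $\lambda$ we have $X\leq N^2\leq\lambda^3$, so the complement of
$\Omega$ contributes at most $1/\lambda$ to $\E X$. We may therefore fix
$\xi_1,\ldots,\xi_N$ such that $\Omega$ holds and $X\geq c\log\lambda$.

Define $K$ by
\[
 \rho_K^k=1-aF,\qquad a=\frac\tau{\lambda^2\log\lambda}.
\]
Then $|aF|\leq C\tau\varepsilon$ and $|aF''|\leq C\tau$. Fix $\tau>0$,
depending only on $n$ and $k$, so small that
$\|\rho_K-1\|_\infty\leq\varepsilon$ and Lemma~\ref{lem:convex} applies.
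By Lemma~\ref{lem:Radon}, $K$ is $k$-admissible. Finally,
\[
 \frac{\vol_n(K)}{\kappa_n}-1
 \geq-CaN\lambda^{-k}+ca^2X
 \geq-C\lambda^{-k-1}+\frac c{\lambda^4\log\lambda}.
\]
Since $k\geq4$, the second term dominates as $\lambda\to\infty$.
\end{proof}

\section{An extension to arbitrary smooth bodies}\label{sec:general}

For a general body $L$, the linear term in the expansion of the volume
carries a weight. We show first that any $C^2$ weight is harmless.

\begin{lemma}\label{lem:weight}
Let $4\leq k\leq n-1$. If $h\in C^2(\Sph^{n-1})$ is even, then
\[
 \int hf_\lambda\dd\sigma=o(\lambda^{-3})\qquad(\lambda\to\infty).
\]
\end{lemma}

\begin{proof}
For $j=0,2$, the function $t^j(1+it)^{-k}$ is holomorphic in the closed
lower half-plane and is $O(|t|^{-2})$ at infinity. By Cauchy's theorem,
\begin{equation}\label{eq:moments}
 \int_\R\varphi_k(t)\dd t=\int_\R t^2\varphi_k(t)\dd t=0,
\end{equation}
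and both integrals converge absolutely.

Integrating over parallels, we get
$\int hf_\lambda\dd\sigma=\int_\R\varphi_k(\lambda t)H(t)\dd t$, where
\[
 H(t)=c_n(1-t^2)^{(n-3)/2}
 \int_{\Sph^{n-2}}h\bigl(\sqrt{1-t^2}\,v,t\bigr)\dd\sigma(v)
\]
for $|t|<1$, and $H(t)=0$ otherwise. The function $H$ is bounded, even, and
of class $C^2$ near zero. We can therefore write
\[
 H(t)=H(0)+\tfrac12H''(0)t^2+t^2r(t),
\]
where $r$ is bounded on $\R$ and $r(t)\to0$ as $t\to0$. By
\eqref{eq:moments},
\[
 \int hf_\lambda\dd\sigma
 =\lambda^{-3}\int_\R t^2\varphi_k(t)\,r(t/\lambda)\dd t.
\]
The last integral tends to zero by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Define $K$ by
\[
 \rho_K^k=\rho_L^k-af_\lambda,\qquad a=\tau\lambda^{-2}.
\]
By Lemma~\ref{lem:estimates}, $\|af_\lambda\|_{C^2}\leq C\tau$ for all
$\lambda\geq1$. Condition \eqref{eq:curvature} is open, so we can fix
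$\tau>0$ such that, for all $\lambda\geq1$, the body $K$ is convex,
$\|\rho_K-\rho_L\|_{C^2}<\delta$, and $|af_\lambda|\leq\rho_L^k/2$. For
$E\in G(n,k)$, Lemma~\ref{lem:Radon} gives
\[
 \vol_k(L\cap E)-\vol_k(K\cap E)=\kappa_k\,a\,R_kf_\lambda(E)>0.
\]
Apply \eqref{eq:Taylor} with $y=af_\lambda/\rho_L^k$ and $q=n/k$. By
Lemmas~\ref{lem:weight} and~\ref{lem:estimates},
\begin{align*}
 \frac{\vol_n(K)-\vol_n(L)}{\kappa_n}
 &\geq-qa\int\rho_L^{n-k}f_\lambda\dd\sigma
 +c_qa^2\int\rho_L^{n-2k}f_\lambda^2\dd\sigma\\
 &\geq\bigl(c\tau^2-o(1)\bigr)\lambda^{-5}.
\end{align*}
This is positive for large $\lambda$.
\end{proof}

\begin{corollary}
Let $n\geq5$. The convex bodies $L$ for which \eqref{eq:BP} implies
$\vol_n(K)\leq\vol_n(L)$ for every convex body $K$ form a nowhere dense set
in the Hausdorff metric.
\end{corollary}

\begin{proof}
Bodies with $C^2$ boundary of positive curvature are dense. For such a body
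$L$, let $K$ be given by Theorem~\ref{thm:general} with $k=n-1$. All the
inequalities there are strict, and $G(n,n-1)$ is compact. They therefore
persist, with the same $K$, on a neighborhood of $L$.
\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{A remark on the critical dimension}

The following informal count is not used in the proofs. Convexity permits a
perturbation of frequency $\lambda$ to have amplitude $a$ of order
$\lambda^{-2}$. The Radon transform over hyperplanes reduces a spherical
harmonic of degree $\lambda$ by a factor of order $\lambda^{-(n-2)/2}$. If
one repairs the sections by shrinking the whole body, one loses volume of
order $a\lambda^{-(n-2)/2}$ and gains volume of order $a^2$. The gain is of
larger order only for $n\geq7$.

For $f_\lambda$ no repair is needed, because its transform already has one
sign. The loss is of order $a\lambda^{-(n-1)}$ and the gain is of order
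$a^2/\lambda$. The gain now prevails for $n\geq5$, which is the full range
allowed by \cite{Gar2,Zh2}. Likewise, the restriction $k\geq4$ in
Theorems~\ref{thm:main} and~\ref{thm:general} cannot be relaxed, by
\cite{LLX}.

\subsection{A remark on extremal bodies for the slicing inequality}

Let $n\geq5$. If $K$ and $L$ are as in Theorem~\ref{thm:general} with
$k=n-1$, then $S(K)>S(L)$. Hence no body with $C^2$ boundary of positive
curvature maximizes \eqref{eq:slicing}, even locally in the $C^2$ topology.
In contrast, Theorem~\ref{thm:threshold} and scaling show that the ball is
a local maximizer in the $C^{n-2}$ topology. We do not know the global
maximizers for any $n\geq5$.

\end{document}
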